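# Optimally robust polynomial-time procedures for polytomous logistic regression models

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper constructs an estimator for the polytomous logistic regression model that is computable in polynomial time and whose error under contamination has the smallest possible order. The only assumption on the covariates is that they have a log-concave density within each category. Suppose that an adversary replaces a fraction $\varepsilon$ of a sample of polynomial size, changing both covariates and responses. The squared Hellinger error of the fitted probabilities is then at most $C\varepsilon$, plus an arbitrarily small sampling term. The constant $C$ does not depend on the coefficients, the design, the number of covariates or the number of categories, and $\varepsilon$ need not be known. Estimators of the coefficients, Wald-type tests that are valid in finite samples, and a nearly linear bound in total variation are also obtained. As a consequence, multiclass linear classifiers can be learned agnostically, under every log-concave distribution and in polynomial time, to within a universal constant factor of the optimal error.

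**MSC**: 62F35, 62J12, 68Q32

**Keywords**: Adversarial contamination; Agnostic learning; Log-concave distributions; Polytomous logistic regression; Robustness; Wald-type test statistics.

## 1 Introduction

The polytomous logistic regression model (PLRM) is the standard way of relating a nominal response, such as a diagnosis, to explanatory variables. It plays the same part in econometrics and machine learning, where it is called the multinomial logit or softmax model.

Let the response $Y$ have $J=d+1$ categories, and let $x=(1,x_1,\dots,x_k)^T$ contain the intercept and $k$ covariates. The PLRM states that

$$P(Y=j\mid x)=\pi_j(x,\beta)=\frac{\exp(\beta_j^Tx)}{\sum_{i=1}^J\exp(\beta_i^Tx)},\qquad \beta_J=0. \tag{1}$$

A few outliers can ruin the maximum likelihood estimator of $\beta$. Castilla, Ghosh, Martín and Pardo (2018) therefore proposed minimum density power divergence estimators (MDPDEs), with associated Wald-type tests, and studied them through influence functions and simulations. An influence function describes an infinitesimal contamination at a fixed parameter. It leaves open how well the model can be fitted, by a computable procedure, when a positive fraction of the data is wrong. The following example shows where the difficulties lie.

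**Example 1 (Three obstacles).**

(a) An observation contributes $\psi_\lambda(y,\pi(x,\beta))\otimes x$ to the estimating equation of the MDPDE, where $\psi_\lambda\neq0$. If $k>d$, there is a nonzero vector $z=(0,z_1,\dots,z_k)^T$ orthogonal to every $\beta_j$. Along $x+sz$ the probabilities are constant, so the influence grows linearly in $s$ for every $\lambda$. Weights based on fitted probabilities alone do not control leverage.

(b) With two categories, one standard normal covariate and a large slope $s$, the information lies in a layer of probability about $1/s$. Outliers placed in that layer have ordinary covariate values, yet a contamination fraction $\varepsilon$ acts there like a fraction $s\varepsilon$.

(c) If the categories are compared two at a time, the same outlier can disturb $J-1$ comparisons. $\square$

Several lines of work address parts of the problem. Classical robust estimators, such as that of Bianco and Yohai (1996) and the MDPDE, minimize nonconvex criteria. The $\rho$-estimators of Baraud and Chen (2020) have Hellinger risk bounds under contamination, but come with no polynomial-time algorithm. Efficient methods for generalized linear models were given by Diakonikolas et al. (2019) and Prasad et al. (2020). Their guarantees involve bounds on the coefficients or curvature constants of the loss, and deteriorate as the categories become separated.

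The completely separated case is studied in learning theory. There one compares the misclassification rate with opt, the rate of the best linear classifier. For two categories and log-concave covariates, error $O(\mathrm{opt})$ was obtained by Awasthi, Balcan and Long (2017) without an intercept, and by Zheng (2026) with one. For $J$ categories the published bounds are as follows, each up to an additive $\delta$. Polynomial time means polynomial in $k$, $J$ and $1/\delta$.

| Reference | Covariates | Error | Time |
|---|---|---|---|
| Diakonikolas et al. (2025) | Gaussian | $O(\mathrm{opt})$ | $\mathrm{poly}(k)\,2^{\mathrm{poly}(J/\delta)}$ |
| Diakonikolas, Iakovidis and Ma (2026) | Gaussian | $\tilde O(J^{3/2}\sqrt{\mathrm{opt}})$ | polynomial |
| Diakonikolas, Kane and Ma (2026) | log-concave | $\tilde O(J\,\mathrm{opt})$ | polynomial |
| Diakonikolas, Kane and Ma (2026) | log-concave | $O(J\,\mathrm{opt})$ | quasi-polynomial |
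| **Theorem 10 below** | log-concave | $O(\mathrm{opt})$ | polynomial |

In this paper we treat the whole PLRM, from no signal to complete separation, and allow outliers in the covariates as well as in the responses. Each pair of categories receives its own coefficient vector, and all these vectors are fitted by one joint likelihood. Every estimating equation then compares two log-concave measures, whose moments can be checked on their own scale. Each observation has total weight at most one over all the equations, so an outlier is paid for only once.

Several ingredients are borrowed. Pairwise fitting goes back to Begg and Gray (1984), and the coupling formula $q_j$ in (2) is due to Price et al. (1995). Alternating a fit with the removal of outliers follows Diakonikolas et al. (2019), and removing outliers near the current boundary follows Awasthi, Balcan and Long (2017). The use of moment certificates comes from Kothari, Steinhardt and Steurer (2018). We rely on the certificates for log-concave measures of Letwin (2026) and Storozhenko (2026), which Zheng (2026) also uses. The new step is the analysis of the joint pairwise likelihood, which gives a bound free of $\beta$ and $J$.

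Section 2 defines the estimator and states the main theorem. Section 3 treats linear hypotheses. Section 4 covers optimality, total variation and classification. Section 5 discusses the tuning parameters, and Section 6 concludes. The proofs are in the Appendix.

## 2 Filtered pairwise likelihood estimator for the PLRM

Let $P_j$ be the measure $P(x\in\cdot\,,Y=j)$, let $\mu=\sum_jP_j$, and write $\pi_j=\pi_j(\cdot,\beta)$. We call a finite nonzero measure *log-concave* if the last $k$ coordinates of $x$ have a log-concave density under it.

**Assumption (A).** Model (1) holds and every $P_j$ is log-concave.

The functions $\log\pi_j$ are concave, so (A) holds for every $\beta$ whenever $\mu$ is log-concave. It also holds in Gaussian linear discriminant analysis, and it is preserved by case-control sampling. The measures $P_j$ are unknown.

**Definition 2.** Data $(x_n,y_n)$, $n=1,\dots,N$, are *$\varepsilon$-contaminated* if they are obtained from an independent and identically distributed *clean sample* by replacing at most $\varepsilon N$ observations. The replacements are arbitrary and may depend on the whole clean sample.

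For fitted probabilities $p=(p_1,\dots,p_J)$ we use the losses

$$h^2(p,\pi)=\int\sum_j(\sqrt{p_j}-\sqrt{\pi_j})^2\,d\mu,\qquad \ell_1(p,\pi)=\int\sum_j|p_j-\pi_j|\,d\mu .$$

For a finite measure $F$, let $|F|$ be its mass and $S(F)=|F|^{-1}\int xx^TdF$.

Let $\theta=(u_{ij})_{i<j}$ consist of unrestricted vectors in $\mathbb R^{k+1}$, and put $u_{ji}=-u_{ij}$ and $u_{jj}=0$. Define

$$q_j(x)=\Big\{\sum_i\exp(u_{ij}^Tx)\Big\}^{-1},\qquad a_{ij}(x)=q_j(x)\exp(u_{ij}^Tx). \tag{2}$$

If $u_{ij}=\beta_i-\beta_j$, then $q_j=\pi_j$ and $a_{ij}=\pi_i$. For every $\theta$, the functions in (2) are log-concave and satisfy

$$\sum_ia_{ij}=1,\qquad \sum_jq_j\le1. \tag{3}$$

To prove the inequality, sum $2q_iq_j\le q_j^2e^{u_{ij}^Tx}+q_i^2e^{u_{ji}^Tx}$ over $i$ and $j$. This gives $(\sum_jq_j)^2\le\sum_jq_j$.

Given weights $w_n\in[0,1]$, we use the convex criterion

$$L_w(\theta)=-\frac1N\sum_nw_n\log q_{y_n}(x_n).$$

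Each *pair* $e=(i,j)$, $i<j$, has two *cells*. The cell $e+$ has category $j$ and weight function $a_{ij}$. The cell $e-$ has category $i$ and weight function $a_{ji}$.

For a cell $c$ with category $y(c)$ and weight function $a_c$, let $F_c=a_cP_{y(c)}$. This measure is log-concave. Its observed version $\hat F_c$ puts mass $w_na_c(x_n)/N$ at $x_n$ for each $n$ with $y_n=y(c)$. Write $m_c=|F_c|$ and $\hat m_c=|\hat F_c|$. The gradient with respect to the block $\theta_e=u_{ij}$ is

$$\frac{\partial L_w}{\partial\theta_e}=\int x\,d(\hat F_{e+}-\hat F_{e-}). \tag{4}$$

Fix an even integer $t\ge4$. A *positive functional* is a linear functional $\mathcal E$, defined on the homogeneous polynomials of degree $t$ in $v\in\mathbb R^{k+1}$, that is nonnegative on squares. Evaluation at a point is an example. As explained in Appendix A.2, there is a constant $\kappa$, depending only on $t$, such that

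$$\mathcal E\Big[\int(v^Tx)^t\,dF\Big]\le\kappa\,|F|\;\mathcal E\big[(v^TS(F)v)^{t/2}\big] \tag{5}$$

for every log-concave $F$ and every positive $\mathcal E$. The algorithm looks for cells that violate (5) by a wide margin. Given an accuracy $\delta\in(0,1/2]$, put $m_0=\delta/J^2$ and $K=20\cdot2^{t/2}(\kappa+1)$.

> **Algorithm.** Start with all $w_n=1$ and repeat the following steps.
>
> 1. **Fit.** Minimize $L_w$ accurately enough that, for every pair $e$ and every $v$,
> $$\Big|\int v^Tx\,d(\hat F_{e+}-\hat F_{e-})\Big|\le m_0^2\Big\{\int(v^Tx)^2d(\hat F_{e+}+\hat F_{e-})\Big\}^{1/2}. \tag{6}$$
> 2. **Check.** For each cell, maximize $\Lambda_c=\hat m_c^{-1}\int\mathcal E[(v^Tx)^t]\,d\hat F_c$ over positive $\mathcal E$ with $\mathcal E[(v^TS(\hat F_c)v)^{t/2}]\le1$. Either certify that the maximum is at most $2K$, and the cell *passes*, or find an $\mathcal E$ with $\Lambda_c>K$, and the cell *fails*. Empty cells pass. For a failing cell put $\tau_c(x)=\mathcal E[(v^Tx)^t]/\Lambda_c$.
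> 3. **Record.** Store $(w,\theta)$ with its cost $r+f$, where $r=N^{-1}\sum_n(1-w_n)$ and $f=\sum_{c\text{ fails}}\hat m_c$. Stop if no cell fails.
> 4. **Filter.** Let $s_n$ be the sum of $a_c(x_n)\tau_c(x_n)$ over the failing cells of category $y_n$. Multiply each $w_n$ by $1-s_n/\max\{s_l:w_l>0\}$.
>
> Return the record of smallest cost.

**Definition 3.** The *filtered pairwise likelihood estimator* (FPLE) is $\hat\pi_j=q_j/\sum_iq_i$, evaluated at the returned parameter $\hat\theta=(\hat u_{ij})$.

The algorithm has at most $N+1$ rounds. Each round solves one smooth convex problem and at most $2J^2$ semidefinite programs. For fixed $t$ it runs in polynomial time (Appendix A.1).

From now on, $C$ and $C_1,C_2,\dots$ denote constants that depend only on $t$. With $t=4$ they are universal.

**Theorem 4.** *Assume (A) and let $N\ge(Jk/\delta)^C$. There is an event of probability at least $1-\delta$, determined by the clean sample, on which*

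$$h^2(\hat\pi,\pi)\le C(\varepsilon+\delta)$$

*for every $\varepsilon\in[0,1]$ and every $\varepsilon$-contamination of that sample.*

The theorem needs no bound on $\beta$, no lower bound on the category probabilities and no condition on the Fisher information.

The vectors $\hat u_{ij}$ estimate the log-odds coefficients $\beta_i-\beta_j$. For $J\geq3$ they need not be exact differences. A fit of the exact form (1) can also be found, at the price of a factor $J^2$.

**Theorem 5.** *Suppose that a number $\bar\gamma\in[\varepsilon+\delta,1]$ is given. On the event of Theorem 4 one can compute $\tilde\beta$ such that*

$$h^2(\pi(\cdot,\tilde\beta),\pi)\le CJ^2\bar\gamma,$$

*in time polynomial in the size of the data and in $\log(2+\|\beta\|)$.*

## 3 Wald-type test statistics for testing linear hypotheses

Consider $H_0:L^T\beta=h_0$ against $H_1:L^T\beta\ne h_0$, where the matrix $L$ has full column rank. Suppose again that an upper bound $\bar\gamma\ge\varepsilon+\delta$ is given.

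**Definition 6.** At the returned record, let $E^*$ be the set of pairs with $\hat m_{e+}+\hat m_{e-}\ge C_1\bar\gamma$. For $b=(b_1,\dots,b_J)$ with $b_J=0$, put

$$W(b)=\sum_{e=(i,j)\in E^*}\int\{(\hat u_{ij}-b_i+b_j)^Tx\}^2\,d(\hat F_{e+}+\hat F_{e-}).$$

The *Wald-type statistic* is $W_0=\min\{W(b):L^Tb=h_0\}$, and $H_0$ is rejected when $W_0>C_2\bar\gamma$. Let $\hat\beta$ be an unrestricted minimizer of $W$.

Both minimizations are weighted least squares problems. We measure distances by the Fisher information, and we write $\omega$ for the smallest overlap of two categories:

$$\|b\|_I^2=\sum_{i<j}\int\pi_i\pi_j\{(b_i-b_j)^Tx\}^2d\mu,\qquad\omega=\min_{i<j}\int\pi_i\pi_j\,d\mu .$$

**Theorem 7.** *The constants $C_1,\dots,C_4$ can be chosen so that the following statements hold on the event of Theorem 4.*

*(i) $W(\beta)\le C_2\bar\gamma$. Hence the test has level at most $\delta$, uniformly over the null models satisfying (A) and over all $\varepsilon$-contaminations.*

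*(ii) Suppose that $\omega\ge C_3\bar\gamma$. The test rejects whenever $\|b-\beta\|_I^2>C_4\bar\gamma$ for every $b$ satisfying $H_0$. Moreover,*

$$\|\hat\beta-\beta\|_I\le C\,\omega^{-1/2+1/t}(\varepsilon+\delta)^{1-1/t}.$$

## 4 Robustness properties

We first show that the order $\varepsilon$ in Theorem 4 cannot be improved, even with unlimited data and computation.

**Theorem 8.** *Fix a log-concave $\mu$, any $J\ge2$, any $N$ and $\varepsilon\in(0,1]$. For every estimator $p$ there are a PLRM with covariate distribution $\mu$ and an $\varepsilon$-contamination such that $h^2(p,\pi)\ge\varepsilon/32$ with probability greater than $1/4$. The same is true of the event $\ell_1(p,\pi)\ge3\varepsilon/8$.*

A squared Hellinger error of order $\varepsilon$ implies only an $\ell_1$ error of order $\sqrt\varepsilon$. A second run of the algorithm makes the $\ell_1$ error nearly linear.

Freeze the functions $q_j$ and $a_{ij}$ at $\hat\theta$. Introduce a new vector $\theta_{ij}$ for every *ordered* pair $e=(i,j)$ with $i\ne j$. In $L_w$, replace $-\log q_y(x)$ by

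$$\sum_{i\ne y}a_{iy}(x)\log(1+e^{\theta_{iy}^Tx})+\sum_{j\ne y}q_j(x)\log(1+e^{-\theta_{yj}^Tx}).$$

The cell $e+$ now has category $j$ and weight function $a_{ij}/(1+e^{-\theta_{ij}^Tx})$. The cell $e-$ has category $i$ and weight function $q_j/(1+e^{\theta_{ij}^Tx})$. Formula (4) still holds.

Run the algorithm again on the same data, starting from $w_n=1$. Let $\rho_{ij}(x)$ be $e^{\theta_{ij}^Tx}$ truncated to $[1/2,2]$, and let $\rho_{jj}=1$. Define

$$\tilde q_j=\frac{q_j}{\sum_ia_{ij}\rho_{ij}},\qquad\tilde\pi_j=\frac{\tilde q_j}{\sum_i\tilde q_i}.$$

**Theorem 9.** *Let $G=\int(1-\sum_j\pi_j^2)\,d\mu$, so that $G\le1$. On the event of Theorem 4,*

$$\ell_1(\tilde\pi,\pi)\le C\big\{(\varepsilon+\delta)+G^{1/t}(\varepsilon+\delta)^{1-1/t}\big\}.$$

Thus every exponent below one is attained in polynomial time, uniformly in $\beta$, $k$ and $J$.

The last result makes no assumption on the responses. A *linear classifier* is a map $x\mapsto\arg\max_jb_j^Tx$, with ties resolved in favour of the smallest index.

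**Theorem 10.** *Let $(x,Y)$ have any distribution in which $x$ is log-concave, and let* opt *be the infimum of the misclassification probabilities of linear classifiers. Compute the FPLE with $t=4$ from $\varepsilon$-contaminated data of size $N\ge(Jk/\delta)^C$. With probability at least $1-2\delta$, the classifier $\arg\max_j\hat\pi_j(x)$ has misclassification probability at most $C(\mathrm{opt}+\varepsilon+\delta)$, where $C$ is universal.*

## 5 On the choice of the tuning parameters

Theorems 4, 9 and 10 need no knowledge of $\varepsilon$, because the choice of the record of smallest cost adapts to it. A bound $\bar\gamma$ is used only in Theorems 5 and 7. The accuracy $\delta$ may be taken as small as the condition on $N$ permits.

For the Hellinger loss and for classification, $t=4$ suffices, and one may then take $\kappa=80$. A larger $t$ improves the exponents in Theorems 7 and 9. It also raises the degrees of the polynomials that bound the sample size and the running time.

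## 6 Concluding remarks

Under log-concavity within categories, the optimal Hellinger error for the contaminated PLRM can be attained in polynomial time up to a universal constant. High dimension, near separation and a large number of categories do not increase it.

The results are theoretical. The constants and the exponent in the sample size have not been optimized, and no claim is made about small samples or asymptotic efficiency. Assumption (A) excludes dummy covariates. We do not know whether the factor $J^2$ in Theorem 5 can be removed.

## Appendix A: Computation and proofs

### A.1 How to obtain the estimators?

Running times are understood as usual in convex programming, that is, as polynomial in the dimensions and in the number of digits of the data. Each filtering step sets another weight to zero, so there are at most $N+1$ rounds.

For Step 2, restrict to the span of the points of the cell and choose coordinates with $S(\hat F_c)=I$. The problem is then a bounded semidefinite program of size $(k+1)^{O(t)}$. It only has to be solved to constant accuracy.

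For Step 1, put $R=\max_n\|x_n\|$. In both runs, $L_w$ is convex and nonnegative, $L_w(0)\le2\log J$, and the gradient is $O(R^2)$-Lipschitz. At the minimizer of $L_w+\lambda\|\theta\|^2$ we have

$$\|\theta\|^2\le L_w(0)/\lambda,\qquad\|\nabla L_w\|\le2\sqrt{\lambda L_w(0)}.$$

The ellipsoid method therefore finds a point with $\|\nabla L_w\|\le\xi$ in time polynomial in the size of the data and in $\log(1/\xi)$.

It remains to deduce (6). Fix a pair, and let $V(v)$ be the square root on the right of (6). Split (4) as $g_1+g_2$, where $g_1$ collects the atoms of mass less than $\xi$. Then

$$|v^Tg_1|\le\sqrt{N\xi}\,V(v),\qquad\|g_2\|\le\xi(1+NR).$$

The vector $g_2$ lies in the span of the remaining atoms. Hence $|v^Tg_2|\le\sqrt\xi\,(1+NR)\sigma^{-1}V(v)$, where $\sigma$ is the least nonzero singular value of any matrix formed from some of the $x_n$. Since $\log(1/\sigma)$ is polynomial in the size of the data, (6) holds for a $\xi$ with $\log(1/\xi)$ polynomial.

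### A.2 Auxiliary results

Write $\gamma=\varepsilon+\delta$, and write $A\lesssim B$ for $A\le CB$. For finite measures, $\|F-F'\|$ is the $L_1$ distance and $H^2(F,F')=\int(\sqrt{dF}-\sqrt{dF'})^2$. We use the standard inequalities

$$H^2(F,F')\le|F|+|F'|,\qquad\|F-F'\|^2\le2(|F|+|F'|)H^2(F,F'),$$

and $H^2(\sum_iF_i,\sum_iF_i')\le\sum_iH^2(F_i,F_i')$.

We quote two results on log-concave distributions.

* **Storozhenko (2026, Theorem 1.3).** If $Z$ is isotropic and log-concave and $t$ is even, then $(C_*t)^t\|v\|^t-E(v^TZ)^t$ is a sum of squares of polynomials, where $C_*$ is universal. For $t=4$, the inequality of Letwin (2026) allows $(C_*t)^t$ to be replaced by $9$.
* **Carbery and Wright (2001, Theorem 8, degree one).** If $Z$ is log-concave and $\Delta$ is a nonzero affine function, then $P\{|\Delta(Z)|\le s(E\Delta(Z)^2)^{1/2}\}\le Cs$ for all $s>0$, where $C$ is universal.

If $0\preceq A\preceq B$, factoring a difference of powers shows that $(v^TBv)^{t/2}-(v^TAv)^{t/2}$ is a sum of squares. The nonnegative binary form $2^{t-1}(a^t+b^t)-(a+b)^t$ is also a sum of squares. Splitting $v^Tx$ into its mean and its centred part, the first quoted result therefore gives (5) with $\kappa=2^{t-1}\{1+(C_*t)^t\}$.

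For a positive functional, the matrix $\mathcal E[v^{\otimes t/2}(v^{\otimes t/2})^T]$ is positive semidefinite with trace $\mathcal E\|v\|^t$. Hence, for any tensor $T$ with Euclidean norm $\|T\|$,

$$|\mathcal E\langle T,v^{\otimes t}\rangle|\le\|T\|\,\mathcal E\|v\|^t. \tag{7}$$

If $F'\le F$ and $\int|\Delta|^tdF\le A|F|s^t$, Hölder's inequality gives

$$\int|\Delta|^l\,dF'\le A^{l/t}\,(|F'|/|F|)^{1-l/t}\,|F|\,s^l,\qquad l=1,2. \tag{8}$$

Let $\varphi(z)=e^{-z}-1+z$. This function satisfies

$$\varphi(z)\ge(1-e^{-z/2})^2,\qquad\varphi(z)\ge\tfrac13\min(z^2,|z|).$$

The first inequality gives $H^2(F,e^{-\Delta}F)\le\int\varphi(\Delta)\,dF$.

Now let $F$ be log-concave with mass $m$, let $\Delta$ be affine, and put $s^2=m^{-1}\int\Delta^2dF$. By the Carbery–Wright inequality, $|\Delta|$ is at least a fixed multiple of $s$ on half of the mass. So there is a universal $c_0>0$ with

$$\int\varphi(\Delta)\,dF\ge c_0\,m\min(s^2,s). \tag{9}$$

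Treating $s\le1$ and $s>1$ separately, we obtain

$$\eta\,ms\le\frac14\int\varphi(\Delta)\,dF+\frac{\eta^2m}{c_0}\qquad\text{for }0\le\eta\le c_0/4. \tag{10}$$

Let $\mathcal A$ be the class of products of at most two functions of the form $(1+\sum_le^{v_l^Tx})^{-1}$, each having at most $J$ exponential terms. Both runs of the algorithm have the following properties:

* there are at most $J^2$ pairs, and the two cells of a pair have different categories;
* every weight function $a_c$ belongs to $\mathcal A$;
* $\sum_{c:\,y(c)=j}a_c(x)\le2$ for all $j$ and $x$, by (3).

The lemmas below use nothing else about the cells, so they apply to both runs.

For $F=aP_j$, let $F^0$ be its clean empirical version. It puts mass $a(x)/N$ at every observation $x$ of category $j$ in the clean sample.

**Lemma 11.** *If $N\ge(Jk/\delta)^C$, then with probability at least $1-\delta$ the following statements hold for all $j$ and all $F=aP_j$ with $a\in\mathcal A$.*

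*(i) $\big||F^0|-|F|\big|\le m_0$.*

*(ii) If $|F|\ge m_0$, then in linear coordinates with $S(F)=I$ we have $\|\int x^{\otimes l}\,d(F^0-F)\|\le m_0|F|$ for $l=1,2,t$.*

**Proof.** Fix $j$, and let $g$ be a monomial of degree at most $t$ in $z=S(P_j)^{-1/2}x$. By Hölder's inequality and (5) with exponent $2t$, we have $\int g^2dP_j\lesssim1$.

Put $\rho=N^{-1/2}$. In a function of $\mathcal A$, round each exponential down to the grid of multiples of $\rho/J$ in $[0,2/\rho]$. This changes each factor by at most $\rho$. The grid has at most $3JN$ points.

The rounded values of $e^{v^Tx}$ on the sample are determined by at most $3JN^2$ linear inequalities in $v\in\mathbb R^{k+1}$. They therefore form at most $(3JN^2+1)^{k+1}$ patterns. So, on the sample, $\mathcal A$ has a uniform $2\rho$-net whose size has logarithm $O(Jk\log(JN))$. Symmetrization and the maximal inequality for finitely many Rademacher sums give

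$$E\sup_{a\in\mathcal A}\Big|\int g\,d(F^0-F)\Big|\lesssim\{Jk\log(JN)/N\}^{1/2}.$$

There are at most $J(t+1)(k+1)^t$ choices of $(j,g)$. Given any $C'$, Markov's inequality shows that all these suprema are at most $(\delta/Jk)^{C'}$ with probability at least $1-\delta$, provided that $C$ is large enough. Taking $g=1$ proves (i).

For (ii), let $v$ be a unit vector. Since $F\le P_j$, the Carbery–Wright inequality gives $F\{|v^Tz|\le s\}\le Cs$. Taking $s=|F|/(2C)$ shows that $S(P_j)\preceq C|F|^{-2}S(F)$. The map from $z$ to coordinates with $S(F)=I$ thus has norm at most $C/m_0$. The norm in (ii) is then at most $(C/m_0)^t(k+1)^{t/2}(\delta/Jk)^{C'}$. For large $C'$ this is at most $m_0^2\le m_0|F|$. $\blacksquare$

The event of Lemma 11 is the event of Theorem 4. We work on it from now on.

At any round, write

$$\hat F_c=F_c^0-D_c+B_c.$$

Here $B_c$ is the contribution of the observations inserted by the adversary. The measure $D_c\le F_c^0$ is the clean mass lost through replacement or filtering. Put $\nu_c=|D_c|+|B_c|+m_0$. By Lemma 11(i) and the three properties above,

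$$|\hat m_c-m_c|\le\nu_c,\qquad\sum_c\nu_c\le4\varepsilon+2r+2\delta. \tag{11}$$

Call a cell *reliable* if $\nu_c\le\eta_0\hat m_c$, where $\eta_0\le1/2$ is a sufficiently small constant depending only on $t$. Write $\|v\|_c^2=v^TS(F_c)v$.

**Lemma 12.** *Let $c$ be reliable, and put $\eta=\nu_c/\hat m_c$.*

*(i) If $c$ fails, then $\int\tau_c\,d(\hat F_c-B_c)\le\hat m_c/10$.*

*(ii) If $c$ passes, then $\frac12S(F_c)\preceq S(\hat F_c)\preceq2S(F_c)$, and for all $v$,*

$$\Big|\int v^Tx\,d(\hat F_c-F_c)\Big|\lesssim\eta^{1-1/t}\,m_c\|v\|_c .$$

**Proof.** Drop the index $c$, choose coordinates with $S(F)=I$, and write $\hat S=S(\hat F)$. Reliability gives $|m-\hat m|\le\eta\hat m$ and $m\ge m_0$. Since $\hat m\le1$, we also have $m_0\le\eta$. By (5), (7) and Lemma 11(ii), every positive functional satisfies

$$\mathcal E\Big[\int(v^Tx)^tdF^0\Big]\le(\kappa+1)\,m\,\mathcal E\|v\|^t. \tag{12}$$

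For a unit vector $v$, inequality (8) then gives $\int|v^Tx|^l\,dD\lesssim\eta^{1-l/t}m$ for $l=1,2$. Since $\hat F\ge F^0-D$,

$$\hat m\,v^T\hat Sv\ge m(1-\eta-C\eta^{1-2/t}).$$

Hence $\hat S\succeq I/2$ when $\eta_0$ is small.

(i) The functional found in Step 2 consequently has $\mathcal E\|v\|^t\le2^{t/2}$. We also have $\tau\ge0$ and $\hat F-B\le F^0$. By (12),

$$\int\tau\,d(\hat F-B)\le\frac{2^{t/2}(\kappa+1)m}{K}=\frac m{20}\le\frac{\hat m}{10}.$$

(ii) Since the cell passes, $\int(v^Tx)^td\hat F\le2K\hat m(v^T\hat Sv)^{t/2}$. Applying (8) to $B\le\hat F$ gives

$$\int|v^Tx|^l\,dB\lesssim\eta^{1-l/t}\,\hat m\,(v^T\hat Sv)^{l/2},\qquad l=1,2.$$

For a unit vector $v$, the case $l=2$ yields

$$\hat m\,v^T\hat Sv\le(1+\eta)m+C\eta^{1-2/t}\hat m\,v^T\hat Sv.$$

Hence $\hat S\preceq2I$ when $\eta_0$ is small. The last assertion follows by adding the bounds with $l=1$ for $F^0-F$, for $D$ and for $B$. $\blacksquare$

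**Lemma 13.** *The returned record satisfies $\sum_c\nu_c+f\lesssim\gamma$. This holds whichever values of $\theta$ are used in Step 1.*

**Proof.** Consider a round with $r\le2\varepsilon$ and $f\ge80\gamma/\eta_0$. By (11), the unreliable cells have total observed mass at most $8\gamma/\eta_0\le f/10$.

Since $\int\tau_c\,d\hat F_c=\hat m_c$, the total score $N^{-1}\sum_nw_ns_n$ equals $f$. The unreplaced observations contribute at most $f/10$ to it through reliable cells, by Lemma 12(i). They contribute at most $f/10$ through unreliable cells. Step 4 therefore removes less weight from the unreplaced observations than from the replaced ones.

The replaced observations can lose weight at most $\varepsilon N$ in all. By induction, $r\le2\varepsilon$ up to and including the first round with $f<80\gamma/\eta_0$. Such a round exists, because the last round has $f=0$. Its cost is at most $C\gamma$, and so is the cost of the returned record. Now apply (11). $\blacksquare$

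At the returned record, define for each pair

$$M_e=m_{e+}+m_{e-},\qquad\varepsilon_e=\nu_{e+}+\nu_{e-}+\sum_{c\in\{e+,\,e-\},\ c\text{ fails}}\hat m_c .$$

Then $M_e\le1$, and $\sum_e\varepsilon_e\lesssim\gamma$ by Lemma 13. Call $e$ *regular* if $\varepsilon_e\le\eta_1M_e$, where $\eta_1\le\min(1/8,\eta_0/4)$ is a sufficiently small constant depending only on $t$.

For an affine function $\Delta=v^Tx$, put

$$\Phi_e=\int\varphi(\Delta)\,dF_{e+}+\int\varphi(-\Delta)\,dF_{e-},\qquad\Gamma_e=\int(e^{-\Delta}-1)\,dF_{e+}+\int(e^{\Delta}-1)\,dF_{e-}.$$

These integrals are finite in all our applications.

**Lemma 14.** *Both cells of a regular pair are reliable and pass, and they satisfy $\min(m_c,\hat m_c)\ge M_e/4$. Moreover, for every affine $\Delta$,*

$$\Phi_e\le2\Gamma_e+C\varepsilon_e(\varepsilon_e/M_e)^{1-2/t}.$$

**Proof.** Applying (6) to the intercept gives $|\hat m_{e+}-\hat m_{e-}|\le m_0\le\varepsilon_e$. Thus $|m_{e+}-m_{e-}|\le2\varepsilon_e$. It follows that $m_c\ge3M_e/8$ and $\hat m_c\ge M_e/4$ for both cells. Hence $\nu_c\le4\eta_1\hat m_c$, so both cells are reliable. Neither fails, because $\hat m_c>\varepsilon_e$.

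Next combine (6) with Lemma 12(ii). The right side of (6) is at most $Cm_0\sum_cm_c\|v\|_c$, since $m_c\ge m_0$. Also $m_0\le\varepsilon_e/M_e$. Therefore

$$\Phi_e-\Gamma_e=\int\Delta\,d(F_{e+}-F_{e-})\le\eta\sum_{c=e\pm}m_c\|v\|_c,\qquad\eta=C(\varepsilon_e/M_e)^{1-1/t}.$$

For small $\eta_1$ we have $\eta\le c_0/4$. By (10), the right side is then at most $\Phi_e/4+\eta^2M_e/c_0$. Hence $\Gamma_e\ge\Phi_e/2-\eta^2M_e/c_0$, as required. $\blacksquare$

### A.3 Proofs of the theorems

**Proof of Theorem 4.** At $\hat\theta$, define for all $i$ and $j$

$$F_{ij}=a_{ij}P_j,\qquad F'_{ij}=q_jP_i,\qquad F^*_{ij}=\pi_jP_i=\pi_i\pi_j\,\mu .$$

Let $\Delta_{ij}=(\hat u_{ij}-\beta_i+\beta_j)^Tx$. By (1) and (2), $F'_{ij}=e^{-\Delta_{ij}}F_{ij}$. For the pair $e=(i,j)$ take $\Delta=\Delta_{ij}$, and note that $\Delta_{ji}=-\Delta_{ij}$.

By (3), $\sum_iF_{ij}=P_j$. Also $\sum_iF'_{ij}=q_j\mu$ and $F'_{jj}=F_{jj}$. The inequality in (3) now gives

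$$\sum_e\Gamma_e=\sum_{i,j}(|F'_{ij}|-|F_{ij}|)=\int\sum_jq_j\,d\mu-1\le0. \tag{13}$$

Let $H_e^2=H^2(F_{ij},F'_{ij})+H^2(F_{ji},F'_{ji})$. For every pair,

$$H_e^2\le\Phi_e,\qquad H_e^2\le\Gamma_e+2M_e.$$

For regular pairs we use Lemma 14. For the other pairs we use the second inequality together with $M_e\le\varepsilon_e/\eta_1$. Summing, and applying (13), we obtain

$$\sum_{e\text{ regular}}\Phi_e+\sum_{e\text{ not regular}}H_e^2\ \lesssim\sum_{e\text{ regular}}\varepsilon_e\Big(\frac{\varepsilon_e}{M_e}\Big)^{1-2/t}+\sum_{e\text{ not regular}}\varepsilon_e\ \lesssim\ \gamma. \tag{14}$$

Subadditivity of $H^2$ then yields

$$\sum_{i,j}H^2(F'_{ij},F^*_{ij})=h^2(q,\pi)=\sum_jH^2(q_j\mu,P_j)\le\sum_{i,j}H^2(F_{ij},F'_{ij})\lesssim\gamma. \tag{15}$$

For each $x$, the vector $\sqrt{\hat\pi}$ is the unit vector nearest to $\sqrt q$, and $\sqrt\pi$ is also a unit vector. Hence $h(\hat\pi,\pi)\le2h(q,\pi)$. $\blacksquare$

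**Proof of Theorem 5.** We describe a procedure that, given $b$, either accepts $b$ or finds a hyperplane separating it from $\beta$.

Run the algorithm with Step 1 replaced by $u_{ij}=b_i-b_j$. Then $q_j=\pi_j(\cdot,b)$. For $e=(i,j)$ we have $F_{e-}=e^{-\Delta}F_{e+}$, where $\Delta=v^Tx$ and $v=b_i-b_j-\beta_i+\beta_j$. In this proof write $H_e^2=H^2(F_{e+},F_{e-})$. Subadditivity gives $h^2(\pi(\cdot,b),\pi)\le2\sum_eH_e^2$.

Call a cell *large* if $\hat m_c\ge A\bar\gamma$, where $A$ is a sufficiently large constant. By Lemma 13, large cells are reliable and pass. Lemma 12(ii) then gives, for all vectors $z$,

$$\Big|\int z^Tx\,d(\hat F_c-F_c)\Big|\le C(\bar\gamma m_c)^{1/2}\|z\|_c, \tag{16}$$

with $C$ independent of $A$.

A pair with no large cell has $H_e^2\lesssim\bar\gamma$. For any other pair define

$$g=\sum\pm\int x\,d\hat F_{e\pm},\quad V=\sum\int xx^Td\hat F_{e\pm},\quad T_e=g^TV^{-1}g,\quad\Phi=\sum\int\varphi(\pm\Delta)\,dF_{e\pm},$$

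where the sums run over its large cells only. Then $\Phi\ge H_e^2$.

We have the identity

$$\pm\int\Delta\,dF_{e\pm}=\int\varphi(\pm\Delta)\,dF_{e\pm}+m_{e\pm}-m_{e\mp}.$$

If both cells are large, the mass differences cancel in the sum. If only one is large, its mass difference is at least $-C\bar\gamma$, by (11) and Lemma 13. For large $A$, inequalities (16) and (10) therefore give

$$g^Tv\ge\tfrac34\Phi-C\bar\gamma. \tag{17}$$

*A large value of $T_e$ gives a separating hyperplane.* We first check that $T_e\lesssim H_e^2+\bar\gamma$. If only the cell $c$ is large, then $T_e=\hat m_c$, because $x$ contains the intercept. The other cell has mass at most $C\bar\gamma$, which gives the bound. If both cells are large, the bound follows from (16), Lemma 12(ii) and the Cauchy–Schwarz inequality

$$\Big|\int z^Tx\,d(F_{e+}-F_{e-})\Big|^2\le2H_e^2\int(z^Tx)^2d(F_{e+}+F_{e-}).$$

By (17), there is thus a constant $A'$ such that $T_e>A'\bar\gamma$ implies $g^Tv\ge\bar\gamma$.

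*If $T_e\le A'\bar\gamma$, then $H_e^2\lesssim\bar\gamma$.* If only one cell is large, both masses are at most $C\bar\gamma$, and the claim follows. If both cells are large, the intercept coordinate gives

$$(\hat m_{e+}-\hat m_{e-})^2\le A'\bar\gamma(\hat m_{e+}+\hat m_{e-}).$$

So either both masses are at most $C\bar\gamma$, and the claim follows again, or both exceed $A''\bar\gamma$, where the constant $A''$ may be fixed as large as we wish. In the latter case, (10) gives

$$g^Tv\le(T_e\,v^TVv)^{1/2}\le C\sum_c(A'\bar\gamma m_c)^{1/2}\|v\|_c\le\tfrac14\Phi+C\bar\gamma .$$

Together with (17), this yields $H_e^2\le\Phi\lesssim\bar\gamma$.

Accept $b$ if no pair has $T_e>A'\bar\gamma$. An accepted $b$ has $h^2\lesssim J^2\bar\gamma$. Otherwise some pair has $g^Tv\ge\bar\gamma$. Since $\|g\|\le R$, we obtain a halfspace that has $b$ on its boundary and contains the ball of radius $\bar\gamma/(2R)$ about $\beta$.

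Apply the ellipsoid method, starting successively from the balls of radius $2,4,8,\dots$ about the origin. Abandon a run when its volume falls below that of the small ball. At the latest, the first run with radius at least $\|\beta\|+1$ accepts a point. The total number of calls is polynomial in $Jk$ and $\log\{(2+\|\beta\|)R/\bar\gamma\}$. $\blacksquare$

**Proof of Theorem 7.** We use the notation of the proof of Theorem 4.

(i) For $e\in E^*$ we have $\varepsilon_e\le C\bar\gamma$ and $M_e\ge(C_1-C)\bar\gamma$. So $e$ is regular when $C_1$ is large. Put $v=\hat u_{ij}-\beta_i+\beta_j$. By (9) and (14), both cells of $e$ satisfy

$$c_0m_c\min(\|v\|_c^2,\|v\|_c)\le\Phi_e\le C\bar\gamma.$$

Since $m_c\ge M_e/4$, a large $C_1$ forces $\|v\|_c\le1$. Lemma 12(ii) now gives

$$W(\beta)\lesssim\sum_{e\in E^*}\sum_{c=e\pm}m_c\|v\|_c^2\lesssim\sum_{e\in E^*}\Phi_e\lesssim\gamma. \tag{18}$$

Under $H_0$ we have $W_0\le W(\beta)$, which proves (i).

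(ii) By (15), $H^2(F_{ij},F^*_{ij})\lesssim\bar\gamma\le|F^*_{ij}|/C_3$ for $i\ne j$. Taking $C_3$ large therefore makes $\|F_{ij}-F^*_{ij}\|/|F^*_{ij}|$ as small as we wish. In particular $M_e\ge\omega$, and every pair is regular and belongs to $E^*$.

Both $F_{ij}$ and $F^*_{ij}$ are log-concave. Apply (8) to the positive and negative parts of their difference. This shows that the matrices $\int xx^TdF_{ij}$ and $\int xx^TdF^*_{ij}$ are within a factor of two of each other. By Lemma 12(ii), the quadratic part of $W$ is then within a constant factor of $\|\cdot\|_I^2$. The triangle inequality gives, for all $b$,

$$\|b-\beta\|_I^2\lesssim W(b)+W(\beta).$$

With (i), this proves the assertion about rejection.

For $b=\hat\beta$ the right side is at most $2W(\beta)$. Since all pairs are regular, (18) and (14) give

$$W(\beta)\lesssim\omega^{-1+2/t}\sum_e\varepsilon_e^{2-2/t}\lesssim\omega^{-1+2/t}\gamma^{2-2/t}.\qquad\blacksquare$$

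**Proof of Theorem 8.** Take two models with zero slopes. Category 1 has probability $\varepsilon/2$ in the first and $\varepsilon/8$ in the second. In each model the other categories are equally likely. The two models are at Hellinger distance at least $\sqrt{\varepsilon/8}$ and at $\ell_1$ distance $3\varepsilon/4$.

A maximal coupling turns a sample from the second model into a sample from the first by changing $3\varepsilon N/8$ observations on average. By Markov's inequality, at most $\varepsilon N$ changes are needed with probability at least $5/8$. Under the second model, let the adversary make these changes whenever they are allowed. Under the first model, let it do nothing.

No output has $h^2<\varepsilon/32$ for both models, and none has $\ell_1<3\varepsilon/8$ for both. For either loss, the two success probabilities therefore add up to at most $1+3/8$. One of them is less than $3/4$. $\blacksquare$

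**Proof of Theorem 9.** The measures $F_{ij}$, $F'_{ij}$ and $F^*_{ij}$ refer to the first run. The quantities $F_{e\pm}$, $M_e$ and $\varepsilon_e$ now refer to the second.

For $e=(i,j)$, put $z=e^{\theta_{ij}^Tx}$ and $z^*=dF'_{ij}/dF_{ij}=e^{-\Delta_{ij}}$. Then

$$F_{e+}=\frac{z}{1+z}\,F_{ij},\qquad F_{e-}=\frac{z^*}{1+z}\,F_{ij}.$$

The function $\Delta=\log(z/z^*)$ is affine and $F_{e-}=e^{-\Delta}F_{e+}$, so $\Gamma_e=0$. For a regular pair, Lemma 14 gives

$$\|F_{e+}-F_{e-}\|\le(2M_e\Phi_e)^{1/2}\lesssim\varepsilon_e^{1-1/t}M_e^{1/t}.$$

The last bound also holds for the other pairs, since they have $\|F_{e+}-F_{e-}\|\le M_e\lesssim\varepsilon_e$.

We have $\sum_{i\ne j}|F^*_{ij}|=G$. Hence (15) gives $\sum_eM_e\le\sum_{i\ne j}(|F_{ij}|+|F'_{ij}|)\lesssim G+\gamma$. By Hölder's inequality,

$$\sum_e\|F_{e+}-F_{e-}\|\lesssim\gamma^{1-1/t}(G+\gamma)^{1/t}. \tag{19}$$

The truncation $\rho$ of $z$ to $[1/2,2]$ satisfies

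$$|\rho-z^*|\le\frac{3|z-z^*|}{1+z}+24(1-\sqrt{z^*})^2. \tag{20}$$

If $z^*\in[1/2,2]$, the first term suffices. This is clear for $z\le2$, and for $z>2$ it holds because $(z-z^*)/(1+z)$ increases in $z$. If $z^*\notin[1/2,2]$, then $|\rho-z^*|\le\max(2,z^*)$, and the second term suffices.

By the definition of $\tilde q_j$,

$$\Big(\sum_ia_{ij}\rho_{ij}\Big)(P_j-\tilde q_j\mu)=\sum_{i\ne j}(\rho_{ij}F_{ij}-F'_{ij}).$$

The first factor on the left is at least $1/2$. Integrating (20) against $F_{ij}$ and summing, we get

$$\ell_1(\tilde q,\pi)\le6\sum_e\|F_{e+}-F_{e-}\|+48\sum_{i,j}H^2(F_{ij},F'_{ij}).$$

Normalizing $\tilde q$ at most doubles this error. The result follows from (15) and (19). $\blacksquare$

**Proof of Theorem 10.** Choose a linear classifier $g$, with coefficients $b$, whose misclassification probability is at most $\mathrm{opt}+\delta$. We may assume that the $b_j$ are distinct, because lowering the intercept of a later duplicate does not change $g$. Ties then have probability zero.

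As $s\to\infty$, the PLRM with covariate distribution $\mu$ and coefficients $s(b_j-b_J)$ converges in total variation to the law of $(x,g(x))$. Fix an $s$ for which the distance is at most $\delta$, and let $\pi$ denote the probabilities of this model. The model satisfies (A). It is within $\mathrm{opt}+2\delta$ of the law of $(x,Y)$ in total variation.

By a maximal coupling and Chebyshev's inequality, with probability at least $1-\delta$ the data are an $(\mathrm{opt}+\varepsilon+3\delta)$-contaminated sample from this PLRM. Theorem 4 then gives $h^2(\hat\pi,\pi)\lesssim\mathrm{opt}+\varepsilon+\delta$ with probability at least $1-2\delta$. Neither the constant nor the sample size depends on $s$.

Let $1_g$ be the probability vector concentrated on $g(x)$, so that $h^2(\pi,1_g)\le2\delta$. Wherever $\arg\max_j\hat\pi_j\ne g$, we have $\hat\pi_{g(x)}(x)\le1/2$. Consequently

$$(1-2^{-1/2})^2\,\mu\{\arg\max_j\hat\pi_j\ne g\}\le h^2(\hat\pi,1_g)\lesssim\mathrm{opt}+\varepsilon+\delta .$$

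Adding the misclassification probability of $g$ completes the proof. $\blacksquare$
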